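\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{From Newton's Laws to the Einstein Relation for a Driven Ball in an Ideal Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we study a hard ball which is pulled by a weak constant force $F$ through an infinite ideal gas in dimension $d\ge3$. The dynamics is Newtonian, there is no thermostat, and all recollisions are kept. The density of the gas is arbitrary, and the mass of the ball is fixed and sufficiently large. We prove that the ball moves like a Brownian motion with drift and that its mobility equals its diffusivity divided by the temperature. The result holds up to times $|F|^{-2-\alpha}$ for some $\alpha>0$. This range includes times at which the drift dominates the fluctuations and the work done by the force diverges.
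\end{abstract}

\maketitle

\section{Introduction}
Einstein's theory of Brownian motion predicts that a particle with diffusivity $D$, suspended in a medium at inverse temperature $\beta$ and pulled by a weak force $F$, acquires the mean velocity
\begin{equation}\label{einstein}
\bar v=\beta DF+o(|F|).
\end{equation}
The basic mechanical model for this situation is the \emph{Rayleigh gas}: a ball collides elastically with point atoms which do not interact with each other, cf.~\cite{BGST,Spohn}. Only the initial state is random. The motion of the ball is not Markovian, because it may meet an atom again after an arbitrarily long time, and because it cannot be hit from a direction which it has already swept clean. Deriving (\ref{einstein}) in such a model with all parameters fixed is a long-standing problem, see \cite{FGL,Spohn} for background.

Most results on the Rayleigh gas remove the memory by a limiting procedure. Holley \cite{Holley} and D\"urr, Goldstein and Lebowitz \cite{DGL} obtained an Ornstein--Uhlenbeck process as the mass ratio tends to infinity, and Calderoni and D\"urr \cite{CD} studied a Smoluchowski limit of this kind. Low density and mean field limits are treated in \cite{BGS,BLB,Fougeres}. At fixed parameters and without a force, Sinai and Soloveichik \cite{SS} and Sz\'asz and T\'oth \cite{ST} proved diffusive bounds on the line. Goldstein, Lebowitz and Ravishankar \cite{GLR} and Erd\H os and Tuyen \cite{ET} proved ergodic properties when the ball is confined by a barrier. The work closest to ours is that of Boldrighini and Soloveichik \cite{BS1,BS2}, who proved (\ref{einstein}) for a rod sliding along a line in a planar gas. In their model the atoms keep their velocity along the rod, and the gas is chosen such that the memory is short and the system seen from the rod is an exponentially ergodic Markov chain. Chernov, Eyink, Lebowitz and Sinai \cite{CELS} proved Ohm's law for a periodic Lorentz gas with a thermostat. We are not aware of a result on the drift of a freely moving ball in a Maxwellian gas at fixed mass and density.

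For stochastic dynamics the theory is well developed. Lebowitz and Rost \cite{LR} established the Einstein relation on the time scale $|F|^{-2}$ by a change of measure. For reversible diffusions in random media it is known even when $t\to\infty$ before $F\to0$, see \cite{GMP,BX}. This route is closed in the mechanical setting. The ball moves along parabolas if $F\ne0$ and along straight lines otherwise, so the two path laws are mutually singular on every time interval.

In this work we prove that, for $d\ge3$, every density and every sufficiently large fixed mass, the displacement of the ball satisfies
\[
X_t\approx \bar v\,t+\sqrt{2D}\,B_t\qquad\text{for }1\ll t\le|F|^{-2-\alpha},
\]
where $B$ is a Brownian motion, $0<D<\infty$, and $\bar v$ obeys (\ref{einstein}). The precise statement is Theorem \ref{thm:main}. It contains the Einstein relation in the scaling of Lebowitz and Rost. It also covers times $t\gg|F|^{-2}$, at which the state has become asymptotically singular with respect to equilibrium and the drift is visible in a single trajectory. The case $F=0$ is included because $D$ has to be constructed, but our subject is the response to the force. We do not treat the limit $t\to\infty$ at fixed $F$.

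The proof rests on the observation that a sufficiently fast atom hits the ball only once. For a heavy ball such atoms are frequent enough to act as a reversible noise on its velocity. This gives a forward-backward martingale decomposition in the spirit of Lyons and Zheng \cite{LZ}, a device closely related to the time reversal arguments of \cite{KV,DFGW}. The same atoms, together with a covariance identity for Poisson processes, show that the ball loses its memory at a polynomial rate, uniformly in the force. The mobility is identified by the transient fluctuation relation, cf.~\cite{ES}. Finally, we leave the neighborhood of equilibrium by coupling the motion to a Markov chain of blocks, to which Bernstein's blocking method applies.

We proceed as follows. Section \ref{s2} fixes the notation and Section \ref{s3} constructs the dynamics. In Section \ref{s4} we derive the martingale decomposition, and in Section \ref{s5} we prove the loss of memory. Section \ref{s6} is devoted to the Einstein relation. We close with a short summary.

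\section{Notation}\label{s2}
Throughout, $d\ge3$. We choose units in which the mass of an atom, the radius of the ball and the temperature equal one. The mass of the ball is $M$, the density of the gas is $\rho>0$, and $|F|\le1$. We write $\gamma_1$ and $\gamma$ for the standard Gaussian densities on $\R$ and $\R^d$, and $\gamma_M$ for the centered Gaussian density, or law, on $\R^d$ with covariance $M^{-1}I$. The indicator of a statement $S$ is written $[S]$.

An atom is a pair $a=(x,v)$ of its position relative to the center of the ball and its velocity. A \emph{state} is a pair $z=(V,\omega)$ of the velocity of the ball and a configuration of atoms. Under the equilibrium law $\Pp$, the velocity $V$ has law $\gamma_M$ and $\omega$ is an independent Poisson process with intensity
\[
\mu(\mathrm da)=\rho\,[|x|>1]\,\gamma(v)\dd x\dd v .
\]
We write $z+a$ for the state with the atom $a$ added and $\Delta_af(z):=f(z+a)-f(z)$. The Mecke formula $\E\sum_{a\in\omega}f(z,a)=\E\int f(z+a,a)\,\mu(\mathrm da)$ is used freely, cf.~\cite{LP}.

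The position and velocity of the ball are $X_t$ and $V_t$, with $X_0=0$, and $V^*(I):=\sup_{t\in I}|V_t|$. The \emph{tube} is the space-time set $\{(t,y):|y-X_t|\le1\}$. The \emph{line} of an atom is its free trajectory, continued to all times. The \emph{record} on a time interval $I$ consists of $(V_t)_{t\in I}$ together with the times, contact points and atom velocities of the collisions in $I$. It generates the $\sigma$-algebra $\F_I$.

The letters $c,C$ stand for positive constants which may change from line to line. They may depend on $d$, $M$ and $\rho$, but never on $F$ or on a time horizon.

\section{The driven Rayleigh gas}\label{s3}
\subsection{Modeling of the collisions}
Between collisions the atoms move freely and $M\dot V=F$. An atom at the point $n$ of the unit sphere with $w:=(V-v)\cdot n>0$ collides according to
\begin{equation}\label{coll}
V'=V-\frac{2w}{M+1}\,n,\qquad v'=v+\frac{2Mw}{M+1}\,n .
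\end{equation}
In particular $v\cdot n=V\cdot n-w$ and $v'\cdot n=V'\cdot n+w$. The incoming flux is
\[
\nu_V(\mathrm da):=\rho\,((V-v)\cdot n)_+\,\gamma(v)\dd n\dd v,\qquad a=(n,v),
\]
and its mass is at most $C(1+|V|)$. The pair $(V,V')$ determines $n$ and $w$. Integrating out the tangential part of $v$, we find that the image of $\nu_V$ under $a\mapsto V'$ has the density
\begin{equation}\label{q}
q(V,V')=\rho\Big(\frac{M+1}2\Big)^dw^{2-d}\,\gamma_1(V\cdot n-w).
\end{equation}
Conservation of energy gives $\gamma_M(V)q(V,V')=\gamma_M(V')q(V',V)$. Moreover, $q(-V,-V')=q(V,V')$.

\subsection{Construction of the dynamics}
For finitely many atoms the flow preserves Lebesgue measure, and almost every trajectory has locally finitely many collisions, all binary and transversal. This is the standard argument for billiards in \cite[Chapter 6]{CFS}, which uses only Poincar\'e recurrence for the flux measure and is not affected by the force.

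Fix $T$ and $R$. Almost surely, only finitely many lines enter the ball $B(0,R+1)$ during $[-T,T]$, and the corresponding atoms determine the motion until $|X_t|$ reaches $R$. The following lemma holds up to that time, and hence without restriction once Proposition \ref{prop:ex} is proved.

\begin{lemma}\label{lem:expl}
Let $t>0$ and let the state at time $0$ have law $\Pp$.
\begin{enumerate}
\item[(i)] Given $\F_{[0,t]}$, the atoms whose lines miss the tube during $[0,t]$ form a Poisson process with intensity $\mu$ restricted to these lines. All other atoms are determined by the record. The same holds for $[-t,0]$.
\item[(ii)] Call a collision at time $t$ \emph{new} if its atom has not collided during $[0,t)$. The new collisions have the predictable intensity $\nu_{V_{t-}}(\mathrm da)\dd t$, restricted to those $a$ whose lines miss the tube during $[0,t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
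Adding or removing atoms whose lines miss the tube does not change the record. The lines which meet it thus form a stopping set, and (i) is the strong Markov property of the Poisson process, cf.~\cite{Rozanov}. For (ii), apply the Mecke formula and parametrize a line by the time $t$ and the point $n$ of its first contact with the tube. The Jacobian of $(t,n)\mapsto X_t+n-tv$ is $|(V_t-v)\cdot n|$.
\end{proof}

Let $\Pp_t$ be the law of the two-sided trajectory whose state at time $t$ has law $\Pp$, and let $\E_t$ be its expectation. We identify $\Pp_0$ with $\Pp$. Reversing all velocities reverses the motion and preserves both $\Pp$ and $F$.

\begin{proposition}\label{prop:ex}
The dynamics exists almost surely for all times. For $T\ge1$ and $p<\infty$,
\begin{equation}\label{crude}
\|V^*([-T,T])\|_p\le C_pT,
\end{equation}
and the number of atoms which collide during $[0,1]$ has bounded moments of all orders. Moreover,
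\begin{equation}\label{density}
\frac{\mathrm d\Pp_t}{\mathrm d\Pp_s}=e^{-F\cdot(X_t-X_s)} .
\end{equation}
If $z_{t-}$ denotes the state just before a collision at time $t$, then for $G\ge0$
\begin{equation}\label{campbell}
\E\sum_{\text{collisions }t\in I}e^{-F\cdot X_t}\,G(t,z_{t-})=\int_I\E\int G(t,z+a)\,\nu_V(\mathrm da)\dd t .
\end{equation}
\end{proposition}
\begin{proof}
Stop the finite system above at time $T$ or when $|X_t|=R$. Let $V^*$ be the largest speed up to then, and let $Q$ be the sum of $1+|v|^2$ over the new collisions. By the energy balance,
\[
M(V^*)^2\le M|V_0|^2+2TV^*+Q .
\]
By Lemma \ref{lem:expl}, the compensators of $Q$ and of the sums of powers of its jumps are at most $C_pT(1+V^*)$. The Burkholder--Rosenthal inequality gives $\|Q\|_p\le C_pT(1+\|V^*\|_p)$. Hence $\|V^*\|_{2p}\le C_pT$ uniformly in $R$, and $R\to\infty$ yields the first assertions.

On a large torus, (\ref{density}) follows from Liouville's theorem, because the kinetic energy increases by $F\cdot(X_t-X_s)$. On a bounded time interval the torus dynamics agrees with ours with probability tending to one, under both laws. This proves (\ref{density}).

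Finally, cut $I$ into dyadic intervals and count only those collisions which are new within their interval. For these, the computation in Lemma \ref{lem:expl}(ii) and (\ref{density}) give (\ref{campbell}) with the corresponding restriction on $a$. The restriction disappears by monotone convergence as the mesh tends to zero.
\end{proof}

\section{A forward-backward martingale decomposition}\label{s4}
In this section we bound the displacement, using only collisions with atoms that outrun the ball. Let $U\ge1$ and $M\ge40$. We call a pair $(W,W')$ a \emph{fast step} if $|W|,|W'|\le2U$ and the value of $w$ in (\ref{coll}) for the transition $W\to W'$ lies in $[8U,46U]$. The atom which causes a fast step satisfies
\begin{equation}\label{fast}
-48U\le v\cdot n\le-6U,\qquad v'\cdot n\ge6U .
\end{equation}
Projecting on $n$, we see that as long as the speed of the ball is at most $U$, this atom meets the ball neither earlier nor later.

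\begin{lemma}\label{lem:poly}
Let $V$ have law $\gamma_M$ and let $L=\lceil M\rceil$. There are random vectors $W_0=V,W_1,\dots,W_L$ such that $W_L$ is independent of $V$ and the following holds on the event $\{|V|\le U\}$. Each $(W_i,W_{i+1})$ is a fast step. The density of $W_i$ is at most $Ce^{80U^2}\gamma_M$. The density of $(W_i,W_{i+1})$ is at most $Ce^{1300U^2}\gamma_M(W)q(W,W')$.
\end{lemma}
\begin{proof}
Put $\varrho=8U/M$ and $\xi_0=0$. For $i\ge1$, let the $\xi_i$ be independent of each other and of $V$, and uniform on the balls of radius $\varrho$ around $(-1)^i4\varrho e_1$. Set
\[
W_i=(1-i/L)V+\xi_i .
\]
If $|V|\le U$, then $|W_i|\le U+5\varrho\le2U$ and $2\varrho\le|W_{i+1}-W_i|\le11\varrho$. Since $w=(M+1)|W_{i+1}-W_i|/2$, the steps are fast.

If $W_i=W$, then $|V|\ge|W|-5\varrho$, so that
\[
\gamma_M(V)\le e^{5M\varrho|W|}\gamma_M(W)\le e^{80U^2}\gamma_M(W).
\]
Integration over $|V|\le U$ against the density of $\xi_i$ gives the first bound. The conditional density of $W_{i+1}$ given $W_i$ is at most $C\varrho^{-d}\le C$. By (\ref{q}) and (\ref{fast}), $q\ge cU^{2-d}e^{-1152U^2}$ on fast steps. The second bound follows.
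\end{proof}

We now fix $\kappa\in(0,1/100]$, to be chosen in Section \ref{s6}, and assume
\begin{equation}\label{mass}
M\ge3\cdot10^5\,d/\kappa .
\end{equation}
For a time horizon $T$ we set
\[
U=U_T:=\Big(\frac{100\,d\log T}{M}\Big)^{1/2},\qquad\text{so that}\qquad e^{1400U^2}\le T^{\kappa/2}.
\]
We call $T$ \emph{admissible} if $|F|\,T^{1/2+\kappa}\le1$ and $T$ exceeds a large constant depending on $d,M,\rho$.

\begin{proposition}\label{prop:disp}
If $T$ is admissible, then outside an event of $\Pp$-probability at most $CT^{-20d}$,
\[
V^*([-9T,9T])\le U\qquad\text{and}\qquad\sup_{|t|\le9T}|X_t|\le r:=\tfrac12T^{1/2+\kappa}.
\]
\end{proposition}
\begin{proof}
By time reversal it suffices to consider $t\ge0$. Until $|X_t|$ reaches $r$ we have $|F\cdot X_t|\le1$. Suppose that the speed exceeds $U$ before then. As the force changes it by less than one per unit time, it exceeds $U-1$ at an earlier integer time or just after an earlier collision. By (\ref{density}), (\ref{campbell}) and the symmetry of $\gamma_Mq$, this has probability at most $CTe^{-MU^2/4}\le CT^{-20d}$.

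It remains to bound, for integers $k\le9T$, the probability of
\[
A_k:=\{V^*([0,k])\le U,\ r-U\le|X_k|\le r\}.
\]
With the vectors of Lemma \ref{lem:poly}, define an $\R^d$-valued density $j$ by
\[
\iint f\,j\dd W\dd W'=\sum_{i=0}^{L-1}\E\big\{V\,[|V|\le U]\,f(W_i,W_{i+1})\big\},
\]
and let $h(W,W'):=j(W,W')/(\gamma_M(W)q(W,W'))$. Then $h$ is supported on fast steps and $|h|\le CT^{\kappa/2}$. Put
\[
b^+(V)=\int h(V,W)q(V,W)\dd W,\qquad b^-(V)=\int h(W,V)q(V,W)\dd W .
\]
By the symmetry of $\gamma_Mq$, for every bounded $f$,
\[
\int f\,(b^+-b^-)\,\gamma_M\dd V=\E\big\{V[|V|\le U]\,(f(W_0)-f(W_L))\big\}=\E\big\{V[|V|\le U]f(V)\big\}.
\]
In the last step we used that $W_L$ is independent of $V$ and that $V[|V|\le U]$ has mean zero. Hence
\begin{equation}\label{div}
b^+(V)-b^-(V)=V\,[|V|\le U]\qquad\text{for a.e. }V.
\end{equation}

Let $\mathcal M^+$ be the compensated sum of $h(V_{t-},V_t)$ over the new collisions in $[0,k]$, stopped when the speed first exceeds $U$. It is the terminal value of a $\Pp_0$-martingale. Let $\mathcal M^-$ be the analogous quantity for the motion run backward from time $k$, with each collision carrying the same value of $h$ as before. It is the terminal value of a backward $\Pp_k$-martingale.

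On $A_k$, every fast step is new in both directions of time by (\ref{fast}). For the same reason the restriction in Lemma \ref{lem:expl}(ii) is void on the support of $h$. Therefore
\[
\mathcal M^\pm=\sum_{\text{collisions }t\le k}h(V_{t-},V_t)-\int_0^kb^\pm(V_t)\dd t\qquad\text{on }A_k .
\]
Since $V_t$ has a density, (\ref{div}) yields the decomposition
\[
X_k=\mathcal M^--\mathcal M^+\qquad\text{a.s. on }A_k .
\]
Both martingales have jumps at most $CT^{\kappa/2}$ and predictable variation at most $CUT^{1+\kappa}$. By Freedman's inequality \cite{vdG}, each exceeds $r/4$ in modulus with probability at most $C\exp(-cT^{\kappa}/U)$ under its own law. On $A_k$ we have $\mathrm d\Pp_0/\mathrm d\Pp_k\le e$. Summing over $k$ completes the proof.
\end{proof}

We record three consequences for admissible $T$. By (\ref{density}), for every function $0\le G\le1$ of the trajectory,
\begin{equation}\label{quasi}
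\E_sG\le e\,\E_tG+CT^{-20d},\qquad|s-t|\le9T .
\end{equation}
By (\ref{crude}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{moments}
\|V^*([-9T,9T])\|_{2d}\le CU,\qquad\Big\|\sup_{|t|\le9T}|X_t|\Big\|_4\le CT^{1/2+\kappa}.
\end{equation}

\section{Loss of memory}\label{s5}
The aim of this section is Proposition \ref{prop:mix}. We first show that long memory would produce a function of the future which almost coincides with a function of the past. We then show that such a function hardly depends on the velocity of the ball or on any single atom. Throughout, $T$ is admissible and $U=U_T$.

\subsection{A covariance estimate}
We use the following identity, cf.~\cite[Theorem 20.2]{LP}. Let $\omega$ be a Poisson process with intensity $\mu$. Obtain $\omega^r$ by keeping each point with probability $r$ and adding an independent Poisson process with intensity $(1-r)\mu$. If $f$, $G$, $\Delta f$ and $\Delta G$ are square integrable, then
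\begin{equation}\label{covid}
\Cov(f,G)=\int_0^1\E\int\Delta_af(\omega)\,\Delta_aG(\omega^r)\,\mu(\mathrm da)\dd r .
\end{equation}
Let $\tau_a=\tau_a(z)$ be the first positive time at which the line of $a$ meets the tube.

\begin{lemma}\label{lem:cov}
Let $f$ and $G$ be functions of the records on $[0,T]$ and $[-2T,0]$, respectively, both bounded by one. For $2\le s\le T$,
\begin{align}
\E\big|\E(f|\F_{[-2T,0]})-\E(f|\F_{[-s,0]})\big|&\le CU^{2d}/s,\label{markov}\\
\big|\E\Cov(f,G\,|\,V_0)\big|&\le2\,\E\int[\tau_a\le s]\,|\Delta_af|\,\mu(\mathrm da)+CU^{2d}/s .\label{cov2}
\end{align}
\end{lemma}
\begin{proof}
Let $z$ and $\tilde z$ both have law $\Pp$, with an arbitrary joint law. Let $V^*$ and $\tilde V^*$ be their largest speeds on $[-9T,9T]$. Suppose that the line of $(x,v)$ meets the tube of $z$ during $[k,k+1]$ and that of $\tilde z$ during $[-j-1,-j]$. Then
\[
|x+kv-X_k|\le1+V^*+|v|,\qquad|x-jv-\tilde X_{-j}|\le1+\tilde V^*+|v| .
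\]
The map $(x,v)\mapsto(x+kv,x-jv)$ has Jacobian $(j+k)^d$. Summing over unit shells in $|v|$ and using the decay of $\gamma$, we find that these lines have $\mu$-measure at most
\[
C(1+V^*)^d(1+\tilde V^*)^d(j+k)^{-d}.
\]
Now sum over $j+k\ge s-1$ and use (\ref{moments}) and $d\ge3$. The lines which meet both tubes, at least one of them at a time of modulus at least $s$, have expected measure at most $CU^{2d}/s$.

By Lemma \ref{lem:expl}(i) we may apply (\ref{covid}) conditionally on $\F_{[-s,0]}$, to the atoms whose lines miss the tube during $[-s,0]$. Both states which then appear have law $\Pp$. Moreover, $\Delta_af$ and $\Delta_aG$ vanish unless the line of $a$ meets the future and the past tube, respectively. Hence
\[
\big|\E\Cov(f,G\,|\,\F_{[-s,0]})\big|\le CU^{2d}/s .
\]
Choosing for $G$ the sign of the difference in (\ref{markov}) proves (\ref{markov}). For (\ref{cov2}), condition on $V_0$ only and split the integral in (\ref{covid}) according to whether $\tau_a\le s$.
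\end{proof}

\subsection{Functions of both the past and the future}
In this subsection $s=T^{1/8}$. Let $\varphi$ and $\psi$ be functions of the records on $[s,2s]$ and $[-3s,-2s]$, respectively, both bounded by one, and assume that
\begin{equation}\label{close}
\E_t|\varphi-\psi|\le CT^{-1/16}\qquad\text{for }0\le t\le s .
\end{equation}
For $0\le t<s$ let $\varphi_t(z)$ and $\psi_t(z)$ be the values of $\varphi$ and $\psi$ on the trajectory whose state at time $t$ is $z$. Thus $\varphi_t$ depends only on the forward record of $z$, and $\psi_t$ only on its backward record. With $W_L$ from Lemma \ref{lem:poly}, let $\Phi_t(\omega)$ be the average of $\varphi_t(W_L,\omega)$ over $W_L$, and set
\[
H_t(V,\omega):=\varphi_t(V,\omega)-\Phi_t(\omega).
\]

\begin{lemma}\label{lem:vel}
For every unit interval $I\subset[0,s)$ we have $\int_I\E|H_t|\dd t\le C\ep$, where $\ep:=T^{-1/64}$.
\end{lemma}
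\begin{proof}
Consider a collision at a time $t\in I$ which takes $(V,\omega+a)$ to $(V',\omega+a')$. Call it \emph{isolated} if $(V,V')$ is a fast step, the backward motion of $(V,\omega)$ has speed at most $U$ for a time $T$, and the same holds for the forward motion of $(V',\omega)$. By (\ref{fast}), the atom then has no other collision within time $T$. On the trajectory through this collision we therefore have
\[
\psi=\psi_t(V,\omega),\qquad\varphi=\varphi_t(V',\omega).
\]

Apply (\ref{campbell}) with the left endpoint of $I$ as the origin of time. The exponential weight is at most $e^{|F|U}\le e$, and different isolated collisions involve different atoms. By Proposition \ref{prop:ex}, (\ref{close}) and the Cauchy--Schwarz inequality,
\[
\int_I\E\int[\text{isolated}]\;\big|\varphi_t(V',\omega)-\psi_t(V,\omega)\big|\,q(V,V')\dd V'\dd t\le CT^{-1/32}.
\]

Now take $W_0,\dots,W_L$ from Lemma \ref{lem:poly}, independent of $\omega$, and restrict to $|V|\le U$. By that lemma and Proposition \ref{prop:disp}, a step fails to be isolated with probability at most $Ce^{80U^2}T^{-20d}$. Consequently both
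\[
\big|\varphi_t(W_{i+1},\omega)-\psi_t(W_i,\omega)\big|\qquad\text{and}\qquad\big|\psi_t(W_i,\omega)-\varphi_t(W_i,\omega)\big|
\]
have expectation, integrated over $I$, at most $CT^{\kappa/2-1/32}\le C\ep$. For the second one we used (\ref{close}). Sum over $i$, note that $\Pp(|V|>U)\le C\ep$, and average over $W_L$, which is independent of $(V,\omega)$.
\end{proof}

Next we remove an atom which is close to the ball. By the previous lemma we may change the velocity of the ball so that it knocks the atom away. Put
\[
b:=\frac1{128(800d+12)},\qquad\Lambda:=T^b,\qquad A:=\Lambda^2,\qquad\delta:=A^{-4},
\]
and let $\Sigma:=\{(x,v):1<|x|<1+\delta,\ |v|\le A\}$.

\begin{lemma}\label{lem:atom}
For every unit interval $I\subset[0,\Lambda+2]$,
\[
\int_I\E\int_\Sigma|\Delta_a\varphi_t|\,\mu(\mathrm da)\dd t\le C\delta A^{-2}+CA^{400d}\sqrt\ep .
\]
\end{lemma}
\begin{proof}
With $\E_\omega$ denoting the expectation over $\omega$ only, set
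\begin{align*}
u(t,V,a)&=\E_\omega|\Delta_a\varphi_t(V,\omega)|,&\bar u(t,a)&=\E_\omega|\Delta_a\Phi_t(\omega)|,\\
h(t,V)&=\E_\omega|H_t(V,\omega)|,&k(t,V,a)&=h(t,V)+\E_\omega|H_t(V,\omega+a)|,
\end{align*}
and $\bar k(t,a)=\int k(t,V,a)\,\gamma_M(\mathrm dV)$. Then $|u-\bar u|\le k$. The set $\Sigma_0=\{1<|x|<2\}$ has finite $\mu$-measure. By the Mecke formula, Lemma \ref{lem:vel} and the Cauchy--Schwarz inequality,
\begin{equation}\label{ksmall}
\int_{I'}\int_{\Sigma_0}\bar k\dd\mu\dd t+\int_{I'}\int(1+|V|)\,h\dd\gamma_M\dd t\le C\sqrt\ep
\end{equation}
for every interval $I'\subset[0,s)$ of length two. It thus suffices to prove the claim with $\bar u$ in place of $\E|\Delta_a\varphi_t|$.

Let $K:=U_A$, which satisfies $1\le K\ll A$. Apply Proposition \ref{prop:disp} with the horizons $2^jA\le T$. It shows that $|X_t|\le Kt$ for all $t\in[0,T]$, outside an event of probability $CA^{-20d}$. Call $a=(x,v)$ \emph{escaping} if $v\cdot x>K|x|$. Outside that event an escaping atom is not hit, so that
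\begin{equation}\label{escape}
\bar u(t,a)\le CA^{-20d}+\bar k(t,a)\qquad\text{if $a$ is escaping}.
\end{equation}

Now let $a\in\Sigma$ not be escaping, and let $n=x/|x|$. Put $B=2K+3$ and take $V$ in the unit ball $\mathcal V_a$ around $Bn$. Consider the motion of the ball and of this atom alone. Since $(v-V)\cdot n\le-2$ and $|v-V|\le CA$, we have $|x+\delta(v-V)|\le1-\delta/2$. The force displaces the ball by at most $\delta^2$. Hence there is a collision at some time $t_c<\delta$, and it is the only one up to time $\delta$.

Let $V_-$ and $V_+$ be the velocities of the ball just before and after this collision, and let $(V',a')$ be the state at time $\delta$. The direction from the ball to the atom stays within $C\delta A$ of $n$. By (\ref{coll}), the velocity of $a'$ in this direction is at least
\[
\frac{2M\,V\cdot n-(M-1)\,v\cdot n}{M+1}-C\delta A^2\ge B-1-K-C\delta A^2>K .
\]
Thus $a'$ belongs to $\Sigma_0$ and is escaping.

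Except with probability $C\delta A$, no atom of $\omega$ meets the tube of this two-body motion during $[0,\delta]$. In that case let $\omega''$ and $\omega'$ be the configuration $\omega$ as seen from the ball at the times $t_c$ and $\delta$. Each of them has the Poisson law restricted to an event, and
\begin{align*}
\varphi_t(V,\omega+a)&=\varphi_{t+\delta}(V',\omega'+a'),\\
\varphi_t(V,\omega)&=\varphi_{t+t_c}(V_-,\omega''),\\
\varphi_{t+t_c}(V_+,\omega'')&=\varphi_{t+\delta}(V',\omega').
\end{align*}
Therefore
\[
u(t,V,a)\le u(t+\delta,V',a')+h(t+t_c,V_-)+h(t+t_c,V_+)+C\delta A .
\]
Using $|u-\bar u|\le k$ twice, and (\ref{escape}) for $a'$, we obtain
\begin{equation}\label{chain}
\begin{split}
\bar u(t,a)\le CA^{-3}&+k(t,V,a)+k(t+\delta,V',a')+\bar k(t+\delta,a')\\
&+h(t+t_c,V_-)+h(t+t_c,V_+).
\end{split}
\end{equation}

Integrate the last five terms against $\mathrm dt\,\gamma_M(\mathrm dV)\,\mu(\mathrm da)$ over the triples considered. By Liouville's theorem for the two-body flow, the image of $\gamma_M\otimes\mu$ under $(V,a)\mapsto(V',a')$ is at most $e\,\gamma_M\otimes\mu$. For the same reason, the image of our measure under the map to $(t+t_c,V_\pm)$ is bounded by the collision flux, that is, by $C\delta(1+|W|)\dd t\,\gamma_M(\mathrm dW)$. By (\ref{ksmall}), the integral is at most $C\sqrt\ep$.

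Finally, $\gamma_M(\mathcal V_a)\ge ce^{-4MK^2}=cA^{-400d}$ and $\mu(\Sigma)\le C\delta$. Average (\ref{chain}) over $V\in\mathcal V_a$ and integrate over $t$ and $a$. Together with (\ref{escape}), this proves the claim.
\end{proof}

\begin{lemma}\label{lem:rigid}
There is $t_*\in[0,1]$ such that $\Var\varphi_{t_*}\le CU^{2d}/\Lambda$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:vel}, choose $t_*$ with $\E|H_{t_*}|\le C\ep$. Then $\E(\varphi_{t_*}|V_0)$ is within $C\ep$ of a constant in $L^1$. By (\ref{close}) and (\ref{cov2}),
\[
\Var\varphi_{t_*}\le C\ep+2J+CU^{2d}/\Lambda,\qquad J:=\E\int[\tau_a\le\Lambda]\,|\Delta_a\varphi_{t_*}|\,\mu(\mathrm da).
\]

Let $\lambda=\delta/(2A)$. The atoms with $\tau_a\le\lambda$ contribute at most $C\lambda$ to $J$, and the event $V^*([0,\Lambda])>U$ contributes at most $C/T$. For $r<\tau_a$, let $z_r$ be the state at time $r$ and $a_r$ the freely transported atom. Then
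\[
\Delta_a\varphi_{t_*}(z)=\Delta_{a_r}\varphi_{t_*+r}(z_r),\qquad\tau_{a_r}(z_r)=\tau_a(z)-r .
\]
The map $a\mapsto a_r$ preserves $\mu$. On $\{V^*([0,\Lambda])\le U\}$ the law of $z_r$ is at most $e\,\Pp$, by (\ref{density}). Averaging over $r\in(\tau_a-\lambda,\tau_a)$ gives
\[
J\le C\lambda+\frac CT+\frac e\lambda\int_{t_*}^{t_*+\Lambda}\E\int[\tau_a\le\lambda]\,|\Delta_a\varphi_t|\,\mu(\mathrm da)\dd t .
\]

An atom with $\tau_a\le\lambda$ lies in $\Sigma$ unless $|v|>A$ or $V^*([0,1])\ge A$. By (\ref{crude}), these exceptions have expected measure at most $C\lambda/A$. Lemma \ref{lem:atom} and the choice of $b$ now yield
\[
J\le C\Lambda\big(A^{-1}+A^{400d+5}\sqrt\ep\big)\le C/\Lambda .\qedhere
\]
\end{proof}

\subsection{Mixing}
Set $\theta:=b/3$. This exponent depends only on $d$, and in particular not on $\kappa$ or $M$.

\begin{proposition}\label{prop:mix}
Let $T$ be admissible and $g=T^{1/4}$. If $f$ is a function of the record on $[g,T]$ and $|f|\le1$, then
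\[
\E\big|\E(f|\F_{[-T,0]})-\E f\big|\le CT^{-\theta}.
\]
\end{proposition}
\begin{proof}
Let $Y_t=\E(f|\F_{[-T,t]})$ for $0\le t\le g$, and let $s=T^{1/8}$. The increments of this martingale are orthogonal. Hence there is an interval $[t_0-2s,t_0+2s]\subset[0,g]$ such that
\[
\E(Y_{t_0+2s}-Y_{t_0-2s})^2\le Cs/g=CT^{-1/8}.
\]
The density $\mathrm d\Pp_t/\mathrm d\Pp_0$ is $\F_{[0,t]}$-measurable, so $Y_t$ is also the conditional expectation under $\Pp_t$. By (\ref{markov}) and (\ref{quasi}), $Y_t$ is within $CU^{2d}/s$ in $L^1(\Pp)$ of a function of the record on $[t-s,t]$ which is bounded by one.

Let $\varphi$ and $\psi$ be these functions for $t=t_0+2s$ and $t=t_0-2s$. After moving the origin of time to $t_0$, they satisfy (\ref{close}), again by (\ref{quasi}). By Lemma \ref{lem:rigid} and (\ref{quasi}), $\varphi$ is within $CT^{-\theta}$ of a constant in $L^1(\Pp)$. The same then holds for $Y_{t_0+2s}$ and, by Jensen's inequality, for $Y_0$.
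\end{proof}

Let $f^+$ denote the same function $f$, evaluated on the record on $[T+g,2T]$. Applying the proposition under $\Pp_T$ and using (\ref{density}) and (\ref{quasi}), we obtain
\begin{equation}\label{restart}
\E\big|\E(f^+|\F_{[0,T]})-\E f\big|\le CT^{-\theta}.
\end{equation}

\section{The Einstein relation}\label{s6}
We now choose
\[
\alpha:=\frac{\theta}{4(d+2)},\qquad\kappa:=\frac\alpha{16},
\]
and we let $M_0$ be the right-hand side of (\ref{mass}). These numbers depend only on $d$.

\subsection{Diffusivity and mobility}
Let $m_F(T)$ and $\Gamma_F(T)$ be the mean and the covariance matrix of $X_T$.

\begin{lemma}\label{lem:D}
There is $D\in(0,\infty)$ with the following property. If $T\to\infty$ along powers of two and $F\to0$ in such a way that $|F|^2T^{1+4\kappa}\to0$, then
\[
\Gamma_F(T)/T\to2D\,I,\qquad m_F(T)/T=DF+o(|F|).
\]
\end{lemma}
\begin{proof}
Let $2T$ be admissible and $g=T^{1/4}$. Write
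\[
X_{2T}=X_T+(X_{T+g}-X_T)+Z .
\]
The middle term, and likewise $X_g$, has $L^2$-norm at most $CgU$. Apply (\ref{restart}) to the coordinates of $X_T-X_g$ and to their products, each coordinate truncated at $T^{1/2+\kappa}$. The truncation errors are negligible by Proposition \ref{prop:disp} and (\ref{crude}). We obtain
\[
\Cov(X_T,Z)=O(T^{1+2\kappa-\theta}),\qquad\Cov(Z)=\Cov(X_T-X_g)+O(T^{1+2\kappa-\theta}).
\]
Together with (\ref{moments}), this gives
\begin{equation}\label{doubling}
\big|\Gamma_F(2T)/(2T)-\Gamma_F(T)/T\big|\le CT^{-\theta/2}.
\end{equation}

For $F=0$ all large $T$ are admissible, so $\Gamma_0(2^j)/2^j$ converges. By isotropy the limit has the form $2D\,I$. For fixed $T_1$ and almost every initial state, the position $X_{T_1}$ is continuous in $F$ at $F=0$, because there are finitely many collisions and all are binary and transversal. By (\ref{crude}), $\Gamma_F(T_1)\to\Gamma_0(T_1)$. Summing (\ref{doubling}) from $T_1$ to $T$, and then letting $T_1\to\infty$, proves the first limit.

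By (\ref{density}) and time reversal we have the fluctuation relation
\[
\E\{G(X_T)e^{-F\cdot X_T}\}=\E\,G(-X_T).
\]
The choice $G(x)=x(1+\tanh(F\cdot x/2))$ turns it into
\[
m_F(T)=\E\{X_T\tanh(F\cdot X_T/2)\}.
\]
By (\ref{moments}) we first obtain $|m_F(T)|\le C|F|T^{1+2\kappa}$. Expanding the hyperbolic tangent then gives
\[
m_F(T)=\tfrac12\Gamma_F(T)F+O(|F|^3T^{2+4\kappa}),
\]
which proves the second limit.

It remains to show that $D>0$. Let $F=0$ and $|u|\le1$, and let $\Pp^u$ be the law obtained by adding $u$ to all initial velocities. By Galilean invariance, $X_T$ under $\Pp^u$ is distributed as $X_T+uT$ under $\Pp$. The record on $[0,T]$ is determined by $V_0$ and the new collisions. Under $\Pp^u$ their intensity is multiplied by $\chi(v)=\gamma(v-u)/\gamma(v)$. By the likelihood formula for marked point processes \cite{Jacod}, the relative entropy of $\Pp^u$ with respect to $\Pp$ on $\F_{[0,T]}$ is at most
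\[
\frac{M|u|^2}2+\E^u\int_0^T\!\!\int(\chi\log\chi-\chi+1)\,\nu_{V_t}(\mathrm da)\dd t\le C|u|^2(1+T).
\]
Take $|u|=cT^{-1/2}$ with $c$ small. By Pinsker's inequality, the laws of $X_T$ and $X_T+uT$ then differ by at most $1/4$ on every set. Applying this to the open ball of radius $|u|T/2$ gives $\Pp(|X_T|\ge|u|T/2)\ge3/8$. Hence $D>0$.
\end{proof}

\subsection{Motion under a weak force}
We are now ready for the main result. The estimates above apply only while the work $F\cdot X_t$ is bounded. To go further, we use that an atom can return after a long time only if it is very slow, and that such atoms are rare when $d\ge3$.

\begin{theorem}\label{thm:main}
Let $d\ge3$. There are $\alpha>0$ and $M_0<\infty$, depending only on $d$, such that for every $M\ge M_0$ and every $\rho>0$ there is $D\in(0,\infty)$ with the following property. Let the initial state have law $\Pp$, and let $t\to\infty$ and $F\to0$ in such a way that
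\[
t\,|F|^{2+\alpha}\le1 .
\]
Then there are deterministic vectors $\bar v=\bar v(F,t)$ with $\bar v=DF+o(|F|)$ such that
\[
\Big(\frac{X_{st}-st\,\bar v}{\sqrt t}\Big)_{0\le s\le1}\longrightarrow\big(\sqrt{2D}\,B_s\big)_{0\le s\le1}
\]
in law on $C([0,1];\R^d)$, where $B$ is a standard Brownian motion. The value $F=0$ is allowed, and then $\bar v=0$.
\end{theorem}
\begin{proof}
Let $\ell$ be the power of two with $t^{1-\alpha}\le\ell<2t^{1-\alpha}$. Put $N=\lceil t/\ell\rceil$, $g=\ell^{1/4}$ and $U=U_\ell$. Then $|F|^2\ell^{1+4\kappa}\le Ct^{-\alpha/4}$. Thus $2\ell$ is eventually admissible, and Lemma \ref{lem:D} applies with $T=\ell$. We set $\bar v:=m_F(\ell)/\ell$.

The $k$-th \emph{block} is the record on $[k\ell,(k+1)\ell]$, for $k\ge0$. Call a block \emph{good} if the following three conditions hold in it:
\begin{itemize}
\item the speed of the ball is at most $U$;
\item its path has diameter at most $\ell^{1/2+\kappa}$;
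\item no colliding atom has incoming or outgoing speed below $v_0:=\ell^{-2/5}$.
\end{itemize}
By Proposition \ref{prop:disp} and (\ref{campbell}), block $0$ fails to be good with probability at most $C\ell^{-20d}+C\ell v_0^d\le C\ell^{-1/5}$.

Let $\mathsf K(w,\cdot)$ be the conditional law under $\Pp$ of block $1$, given that block $0$ equals $w$. Let $w_0,w_1,\dots$ be the Markov chain with kernel $\mathsf K$ started from the law of block $0$, and let $\pi_k$ be the law of $w_k$. By (\ref{density}), every $\pi_k$ is absolutely continuous with respect to $\pi_0$, so the chain is well defined.

We first couple the chain to the true motion in such a way that
\begin{equation}\label{couple}
\text{if $w_0,\dots,w_k$ are good, then they are the true blocks $0,\dots,k$.}
\end{equation}
Suppose that this has been done up to $k$, and that these blocks are good. By Lemma \ref{lem:expl}(i), the true gas at time $(k+1)\ell$ consists of the atoms which have collided, together with a Poisson process on the lines which have missed the tube. The gas which generates $w_{k+1}$ has the same description, but with reference to block $k$ only. We may therefore couple the two gases so that they differ only on lines which met the tube before time $k\ell$ and missed it during block $k$.

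The two motions agree until an atom on such a line is hit. Suppose that $w_{k+1}$ is good and that this happens during block $k+1$. The line then meets the tube at two times whose difference $\sigma$ is at least $\ell$. Its speed is therefore at most
\[
\frac{2+(\sigma/\ell+2)\,\ell^{1/2+\kappa}}{\sigma}\le5\ell^{-1/2+\kappa}<v_0 .
\]
If the atom belongs to the true gas, it left an earlier block with this speed. If it belongs to the other gas, it arrives in $w_{k+1}$ with this speed. Both are excluded, which proves (\ref{couple}).

Next we compare the laws $\pi_k$ in total variation. By (\ref{quasi}), $\pi_1\le e\,\pi_0$ up to a measure of mass $C\ell^{-20d}$. Applying $\mathsf K$ gives the same relation between $\pi_2$ and $\pi_1$. So $w_0,w_1,w_2$ are all good, except with probability $C\ell^{-1/5}$. By (\ref{couple}), $\pi_2$ is within $C\ell^{-1/5}$ of the law of the true block $2$.

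Under $\Pp_\ell$, block $2$ has law $\pi_1$. The density $\mathrm d\Pp_0/\mathrm d\Pp_\ell$ is $\F_{[0,\ell]}$-measurable. Proposition \ref{prop:mix} with $T=2\ell$, applied under $\Pp_\ell$, and (\ref{quasi}) show that the laws of block $2$ under $\Pp_0$ and $\Pp_\ell$ are within $C\ell^{-\theta}$. Hence $\|\pi_2-\pi_1\|\le C\ell^{-\theta}$. A Markov kernel does not increase total variation, so
\begin{equation}\label{pik}
\|\pi_k-\pi_1\|\le Ck\ell^{-\theta}\qquad\text{for all }k\ge1 .
\end{equation}
In particular $w_0,\dots,w_{N-1}$ are all good, and coincide with the true blocks, except with probability $CN^2\ell^{-\theta}\to0$.

Let $\xi_k$ be the displacement of the ball in $w_k$, not counting the first $g$ units of time. By (\ref{restart}), the comparison of $\pi_1$ with $\pi_0$, and (\ref{pik}),
\begin{equation}\label{cond}
\E\big|\E\{f(\xi_{k+1})\,|\,w_0,\dots,w_k\}-\E f(\xi_0)\big|\le C(k+1)\ell^{-\theta}\qquad\text{if }|f|\le1 .
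\end{equation}
Round $\xi_k$ to a grid of mesh $\sqrt\ell/N$, and assign one extra value to the case $|\xi_k|>\ell^{1/2+\kappa}$. There are at most $C(N\ell^\kappa)^d$ possible values. Apply (\ref{cond}) to the indicator of each value and sum over the values and over $k$. The law of the first $N$ rounded variables differs from a product law by at most
\[
CN^{d+2}\ell^{d\kappa-\theta}
\]
in total variation, and this tends to zero by the choice of $\alpha$ and $\kappa$. We can thus find independent copies $\zeta_k$ of $X_\ell-X_g$ such that, with probability tending to one, $|\xi_k-\zeta_k|\le C\sqrt\ell/N$ for all $k<N$.

The omitted initial pieces contribute at most $NgU=o(\sqrt t)$, and $N|\E\zeta_0-\ell\bar v|\le CNgU$ as well. The displacement within a good block is $o(\sqrt t)$, and so is $\ell|\bar v|$. Therefore
\[
\sup_{0\le s\le1}\Big|X_{st}-st\,\bar v-\sum_{k<\lfloor st/\ell\rfloor}(\zeta_k-\E\zeta_k)\Big|=o(\sqrt t)\qquad\text{in probability}.
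\]
By Lemma \ref{lem:D}, $\Cov(\zeta_0)/\ell\to2D\,I$. By (\ref{moments}), $N\,\E|\zeta_0|^4/t^2\le C\ell^{4\kappa}/N\to0$. Donsker's theorem for triangular arrays with Lyapunov's condition completes the proof.
\end{proof}

\begin{corollary}
In the setting of Theorem \ref{thm:main}, let $F=\epsilon\,\mathbf e$ with a unit vector $\mathbf e$, and let $\epsilon\to0$.
\begin{enumerate}
\item[(i)] The process $(\epsilon X_{s/\epsilon^2})_{s\ge0}$ converges in law to $(\sqrt{2D}\,B_s+Ds\,\mathbf e)_{s\ge0}$.
\item[(ii)] If $\epsilon^2t\to\infty$ and $t\le\epsilon^{-2-\alpha}$, then $X_t/(\epsilon t)\to D\,\mathbf e$ in probability.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), apply the theorem with $t=S/\epsilon^2$ for arbitrary fixed $S$. For (ii), note that $\sqrt t=o(\epsilon t)$.
\end{proof}

\begin{remark}
In physical units the drift is $\beta DF$, which is (\ref{einstein}). In case (ii) the work $F\cdot X_t\sim D\epsilon^2t$ diverges. By (\ref{density}), the law of the state at time $t$ is then asymptotically singular with respect to $\Pp$, although the drift is still given by the equilibrium diffusivity.
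\end{remark}

\section{Conclusion}
We have derived drift, diffusion and the Einstein relation between them for a ball in a Maxwellian ideal gas, at fixed mass and density and with all recollisions present. The result holds on a range of times which exceeds the diffusive scale $|F|^{-2}$ by a power of $1/|F|$.

The mass threshold is very large and we have not tried to optimize it. It ensures that atoms which outrun the ball are frequent. The condition $d\ge3$ ensures that long recollisions are rare. Light balls, the planar case, and the existence of a steady state as $t\to\infty$ at fixed force are not covered by our argument.

\end{document}
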